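\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{{\mathbb R}}
\newcommand\TT{{\mathbb T}}
\newcommand\Sp{{\mathbb S}^2}
\newcommand\cA{{\mathcal A}}
\newcommand\cD{{\mathcal D}}
\newcommand\cG{{\mathcal G}}
\newcommand\cL{{\mathcal L}}
\newcommand\cS{{\mathcal S}}
\newcommand\cT{{\mathcal T}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\pa{\partial}
\newcommand\ep{\varepsilon}
\newcommand\ct{c_\theta}
\newcommand\st{s_\theta}
\newcommand\jb[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Global Bounded Solutions]{Global Bounded Solutions of the Non-Cutoff\\ Boltzmann Equation in Plane Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q20, 35A01, 35B40, 35B65, 76P05, 82C40}
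\keywords{Boltzmann equation, non-cutoff cross section, large data, global regularity, interaction functional, Hardy inequality}

\begin{abstract}
We construct global classical solutions of the spatially inhomogeneous Boltzmann equation without angular cutoff, for arbitrarily large data that depend periodically on one space variable. The kinetic factor is $|v-v_*|$ and the angular singularity is mild. The initial datum is only assumed to be bounded with rapid decay in the velocity, and it may contain vacuum. The solution is smooth for positive times, its derivatives are bounded uniformly as $t\to\infty$, and it converges to a Maxwellian. For angular singularities of every order, and for a general class of kinetic factors bounded by $|v-v_*|$, we also prove unconditional pointwise bounds on finite time intervals.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the Cauchy problem for the Boltzmann equation
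\begin{equation}\label{BE}
f_t+v_1\pa_xf=Q(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
for a distribution function $f(t,x,v)\ge0$, where $x\in\TT=\RR/\mathbb Z$ and $v\in\RR^3$. It describes a gas in the whole space whose state is periodic in one coordinate and independent of the other two. Any period $L$ is reduced to $1$ by passing to $Lf(Lt,Lx,v)$. The collision operator is the three-dimensional one,
\[
Q(g,h)=\int_{\RR^3}\int_{\Sp}B(v-v_*,\sigma)\,(g'_*h'-g_*h)\,d\sigma dv_*,
\]
where $h'=h(v')$, $g_*=g(v_*)$, $g'_*=g(v_*')$ and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
Let $\theta$ be the angle between $v-v_*$ and $\sigma$. After the usual symmetrization, $B$ is supported in $\theta\le\pi/2$. We take it of the non-cutoff form
\begin{equation}\label{B}
B=\Phi(|v-v_*|)\,b(\cos\theta),\qquad b(\cos\theta)\approx\theta^{-2-2s}\quad(0<\theta\le\pi/2),\qquad 0<s<1 .
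\end{equation}
Inverse power potentials give $\Phi(r)=r^\gamma$ with $\gamma=1-4s$.

Alexandre, Morimoto, Ukai, Xu and Yang \cite{AMUXY} solved the non-cutoff equation locally in time for large bounded data, and named global existence as the main open question. Global smooth solutions are known in perturbative regimes, for instance near a Maxwellian \cite{AMUXY2,GS} and near vacuum \cite{Ch}. For general data there are renormalized solutions \cite{AV}, whose regularity is unknown. Imbert and Silvestre \cite{IS} proved that a solution stays smooth \emph{provided} its mass, energy and entropy densities stay bounded and no vacuum forms. If these bounds hold uniformly in time, the theorem of Desvillettes and Villani \cite{DV} gives convergence to equilibrium. As far as we know, the bounds have not been verified for any class of inhomogeneous data without a smallness or closeness assumption. They cannot be taken for granted: for $\sqrt3<\gamma\le2$, blow-up in three dimensions has been shown for the Landau equation \cite{BCG} and for the cutoff Boltzmann equation \cite{JSW}.

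In one space dimension an additional tool is available, the interaction functional of Bony \cite{Bony}. Cercignani \cite{Ce1,Ce2} used it to obtain weak solutions. Strong solutions were constructed in \cite{BCP,Wy} for bounded kernels that vanish at small relative speeds. Very recently Zhu \cite{Zhu} proved global well-posedness for hard spheres, with bounds that grow exponentially in time. All these results on strong solutions need the angular cutoff. The purpose of this paper is to treat the equation without it.

We assume that the kinetic factor satisfies
\begin{equation}\label{Phi}
\Phi\in C^1(0,\infty),\qquad 0<\Phi(r)\le r,\qquad |r\Phi'(r)|\le3\Phi(r).
\end{equation}
The upper bound says that the momentum transfer cross section is bounded. Examples are $\Phi(r)=r$ and $\Phi(r)=r(1+r^2/\delta^2)^{(\gamma-1)/2}$ with $-3\le\gamma\le1$, $\delta>0$. Up to a constant factor, the latter is $r^\gamma$ modified at relative speeds $r\lesssim\delta$.

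Put $\jb v=(1+|v|^2)^{1/2}$ and $\rho=\int f\,dv$. Let $\cS$ be the Schwartz class on $\TT\times\RR^3$. By a \emph{smooth solution} on $[0,T)$ we mean a non-negative, non-zero solution in $C^\infty([0,T);\cS)$. The main result is the following.

\begin{theo}\label{main}
Assume \eqref{B} with $\Phi(r)=r$ and $0<s<1/2$. Let $f_0\ge0$ be non-zero, with $\jb v^kf_0\in L^\infty(\TT\times\RR^3)$ for all $k$. Then \eqref{BE} has a solution $0\le f\in C^\infty((0,\infty);\cS)$, attaining $f_0$ in the sense of distributions, with the following properties.
\begin{enumerate}
\item For every $k$, $\ \sup_{t>0}\|\jb v^kf(t)\|_{L^\infty}<\infty$.
\item For every $\tau>0$, $k$ and $\alpha$,
\[
\inf_{t\ge\tau,\,x\in\TT}\rho(t,x)>0,\qquad \sup_{t\ge\tau}\|\jb v^k\pa^\alpha_{t,x,v}f(t)\|_{L^\infty}<\infty .
\]
\item As $t\to\infty$, $f(t)$ converges in $\cS$, faster than any power of $1/t$, to the Maxwellian with the mass, momentum and energy of $f_0$.
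\item If $f_0\in\cS$ and $\int f_0\,dv>0$ on $\TT$, then $f$ is a smooth solution on $[0,\infty)$, and it is the only one.
\end{enumerate}
\end{theo}

The upper bound on finite time intervals holds for many more kernels.

\begin{theo}\label{apriori}
Assume \eqref{B} and \eqref{Phi}, with any $0<s<1$. For every $k$ there is $k'$ such that each smooth solution on $[0,T)$, $T<\infty$, satisfies
\[
\sup_{t<T}\|\jb v^kf(t)\|_{L^\infty}\le C .
\]
Here $C$ depends only on $B,k,T$, on $\|\jb v^{k'}f_0\|_{L^\infty}$ and on a lower bound for the total mass.
\end{theo}

\begin{rema}
The question of \cite{AMUXY} remains open for fully three-dimensional data, for general non-periodic data, and for the unmodified factors $r^\gamma$ with $\gamma<1$. A layer of mass $m$ and thermal speed $V$ is about $mV^{\gamma-1}$ mean free paths thick. So small mass makes a layer transparent, however cold it is, only if $\gamma\ge1$. The same threshold is noted in \cite{Zhu}.
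\end{rema}

We now compare our proof with that of \cite{Zhu}, which is the closest work. Three devices used below also appear there. The interaction functional is localized to intervals whose mass is small by the entropy bound. It is restricted to partners that are not much slower than the given particle. Dissipation is used to pass from $|v_1-v_{*1}|$ to $|v-v_*|$.

The rest of the argument in \cite{Zhu} compares the gain and loss terms and integrates along straight characteristics. Without cutoff both terms are infinite, and $Q$ falls on the singular multiplier of the functional as an operator of order $2s$. There is also no ellipticity bound to absorb this, since the hydrodynamic quantities are exactly what is unknown.

We use the multiplier $(v_1-w_1)/|v-w|$, which is singular only at one point of $\RR^3$. The collisions with each \emph{single} partner $v_*$ control the $H^s$ norm on the spheres centered at $v_*$. A Hardy inequality on these spheres then bounds the action of $Q$ on the multiplier by the dissipation, with a constant that does not depend on $f$. This gives weighted $L^p$ bounds, and a De Giorgi iteration gives $L^\infty$ bounds. Uniformity in time and the lower bound on $\rho$ come from a second multiplier, which shows that no particle can travel with a vacuum region.

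Section \ref{s2} contains the estimates in the velocity variable. In Section \ref{s3} we derive the $L^p$ bounds, and in Section \ref{s4} we prove Theorem \ref{apriori}. Section \ref{s5} makes the bounds uniform in time and excludes vacuum. Theorem \ref{main} is proved in Section \ref{s6}. The last section gives the proof of Lemma \ref{key}, on which the $L^p$ bounds rest.

\section{Estimates on the Collision Operator}\label{s2}

We assume \eqref{B} and \eqref{Phi}. In this section $f\ge0$ is a rapidly decaying function of $v$, and \emph{no constant depends on $f$}. Integrals in $\sigma$ are limits of integrals over $\theta>\theta_0$. Identities are carried out before the limit is taken, and all bounds are uniform in $\theta_0$.

\subsection{Changes of Variables}
Put $z=v-v_*$, $\ct=\cos(\theta/2)$ and $\st=\sin(\theta/2)$. Then
\begin{equation}\label{vprime}
v'=v-\st^2z+\st\ct|z|e ,
\end{equation}
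where $e$ is a unit vector orthogonal to $z$. We write $[\,\cdot\,]_e$ for the mean over $e$. Define
\begin{gather*}
\nu(v)=\int\Phi(|z|)f_*\,dv_*,\qquad N(F)=\int\nu F\,dv,\\
E(u)=\iiint Bf_*(u'-u)^2\,d\sigma dv_*dv,\qquad \cD(u)=E(u)+N(u^2).
\end{gather*}
For fixed $\theta$, polar coordinates give the regular and singular changes of variables
\begin{equation}\label{cov}
\begin{split}
\int[G(v',|z|)]_e\,dv&=\ct^{-3}\int G(v,|z|/\ct)\,dv,\\
\int[G(v',|z|)]_e\,dv_*&=\st^{-3}\int G(v_*,|z|/\st)\,dv_* .
\end{split}
\end{equation}
By \eqref{Phi}, $\tau^3\Phi(r)\le\Phi(r/\tau)\le\tau^{-3}\Phi(r)$ for $\tau\le1$. Hence, for $F\ge0$,
\begin{gather}
\Big|\iiint Bf_*(F'-F)\Big|\le C_0N(F),\qquad \Big|\iint B(f'_*-f_*)\,d\sigma dv_*\Big|\le C_0\nu,\label{canc}\\
\iint\Phi\, f\,[F']_e\,dv_*dv\le\st^{-6}N(F).\label{swap}
\end{gather}
Here \eqref{canc} is the cancellation lemma of \cite{ADVW}. If $\Phi(r)=r$, both integrals in \eqref{canc} are non-negative, also when $\theta$ is restricted to an interval.

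We have $Q(f,h)=\cL h+h\iint B(f'_*-f_*)$ with $\cL h=\iint Bf'_*(h'-h)\,d\sigma dv_*$. Taking $w=v'_*$ as the variable gives the Carleman form
\begin{equation}\label{carl}
\cL h(v)=\iint f(w)\,\frac{b}{\ct^{3}}\,\Phi\Big(\frac{|v-w|}{\ct}\Big)\Big[h\Big(v+\frac{\st}{\ct}|v-w|e\Big)-h(v)\Big]_e d\sigma dw,
\end{equation}
where now $e\perp v-w$.

\subsection{Hardy Inequality}

\begin{lemm}\label{sphere}
For every $u$,
\[
\int f_*\int_0^\infty\Phi(r)r^2\,\|u(v_*+r\,\cdot)\|^2_{H^s(\Sp)}\,dr\,dv_*\lesssim\cD(u).
\]
\end{lemm}

\begin{proof}
Fix $v_*$, $r$ and $\theta$. If $v=v_*+r\omega$, then $v'=v_*+\ct r\omega'$ with $\omega'=\ct\omega+\st e$. Put $a=u(v_*+r\,\cdot)$ and $\tilde a=u(v_*+\ct r\,\cdot)$. Let $P$ be the mean over circles of angular radius $\theta/2$. It is self-adjoint on $L^2(\Sp)$, so
\[
\int_{\Sp}[(\tilde a(\omega')-a(\omega))^2]_e\,d\omega=\|a\|^2+\|\tilde a\|^2-2(Pa,\tilde a)\ge\|a\|^2-\|Pa\|^2 .
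\]
On spherical harmonics of degree $l$, $P$ is multiplication by the Legendre polynomial $P_l(\ct)\in[-1,1]$. Bernstein's inequality gives $P_l(\ct)^2\le2/(\pi l\st)$, which is at most $1/2$ for $\theta\ge4/l$. Thus $\int b\,(1-P_l(\ct)^2)\,d\sigma\gtrsim l^{2s}$ for $l\ge4$, and $E(u)$ controls these degrees. The degrees $l<4$ are controlled by $N(u^2)$.
\end{proof}

We combine this with the fractional Fefferman--Phong inequality \cite[Theorem 1]{SW}, transferred to $\Sp$ by charts. For $V\ge0$ and $1<q\le1/s$ it reads
\begin{equation}\label{FP}
\int_{\Sp}Va^2\lesssim\sup_{\Delta}|\Delta|^{s}\Big(\frac1{|\Delta|}\int_\Delta V^q\Big)^{1/q}\,\|a\|^2_{H^s(\Sp)},
\end{equation}
where $\Delta$ runs over spherical caps.

Consider the functions $\varphi(v)$ such that, for some $w\in\RR^3$,
\begin{equation}\label{adm}
|\nabla^j\varphi(v)|\le|v-w|^{-j},\qquad j=0,1,2,\quad v\ne w .
\end{equation}
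If $s<1/2$, add the two functions $\pm\sgn v_1$. Let $\cA$ be the set of averages of all these functions with respect to probability measures. Put
\[
\Omega_\varphi(v,v_*)=\int b\,\big(\,|[\varphi'-\varphi]_e|+(\varphi'-\varphi)^2\big)\,d\sigma .
\]
Our multipliers are
\[
\chi_0(v,w)=\frac{v_1-w_1}{|v-w|},\qquad \chi(v,w)=\chi_0(v,w)\,\frac{\jb w^2}{\jb w^2+|v-w|^2}.
\]
The last factor is a smooth function of $(1,w,v-w)$, homogeneous of degree zero. So $\chi_0$ and $\chi$ satisfy \eqref{adm} in each variable, up to a constant factor. Also $0\le(v_1-w_1)\chi\le\jb w$. Set
\[
X(F)=\iint z_1\chi(v,v_*)f_*F\,dv_*dv,\qquad N_L(F)=\iint_{\jb v\le L\jb{v_*}}\Phi f_*F\,dv_*dv .
\]

\begin{lemm}\label{hardy}
For $\varphi\in\cA$, $L\ge1$ and $0<\delta<1$,
\begin{gather}
\iint\Phi\,\Omega_\varphi f_*u^2\lesssim\cD(u),\qquad \Big|\int\varphi\,Q(f,f)\,dv\Big|\lesssim\cD(\sqrt f),\label{H1}\\
N_L(u^2)\lesssim\delta^s\cD(u)+L^2\delta^{-2}X(u^2).\label{H2}
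\end{gather}
\end{lemm}

\begin{proof}
Write $z=r\omega$. Since $\Omega_\varphi$ is convex in $\varphi$, we need not consider averages.

Let $\varphi$ satisfy \eqref{adm} and put $d=|v-w|$. For $\theta\le d/r$, Taylor's formula and \eqref{vprime} bound the integrand of $\Omega_\varphi$ by $Cb\,\theta^2(r/d+r^2/d^2)$. For larger $\theta$ we bound it by $Cb$. Hence
\[
\Omega_\varphi\lesssim1+(r/d)^{2s}=1+|\omega-(w-v_*)/r|^{-2s}.
\]
For this weight and $q<1/s$, the supremum in \eqref{FP} is bounded uniformly in $w,v_*,r$.

Let $\varphi=\sgn v_1$ and $s<1/2$. Write $\omega_1=\cos\alpha$, and let $\cos\alpha_0$ be the point of $[-1,1]$ closest to $-v_{*1}/r$, with $\alpha,\alpha_0\in[0,\pi]$. With $d=|\alpha-\alpha_0|$ we have
\[
|v_1|\ge r|\cos\alpha-\cos\alpha_0|\gtrsim rd(d+\sin\alpha),\qquad |v_1'-v_1|\le r\theta(\theta+\sin\alpha).
\]
So $\varphi'\ne\varphi$ forces $\theta\gtrsim d$, and $\Omega_\varphi\lesssim d^{-2s}$. Since $d$ is the distance from $\omega$ to a circle, the supremum in \eqref{FP} is uniformly bounded for $q<1/(2s)$.

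In both cases Lemma \ref{sphere} gives the first inequality in \eqref{H1}. The second follows from $\int\varphi\,Q(f,f)=\iiint Bf_*f(\varphi'-\varphi)$.

For the part $|\omega_1|\le\delta$ of $N_L$, use \eqref{FP} with $V=1_{|\omega_1|\le\delta}$ and $q=1/s$. On the remaining part $|z|\le2L\jb{v_*}$, so $z_1\chi\ge\delta^2|z|/(5L^2)\ge\delta^2\Phi/(5L^2)$.
\end{proof}

\subsection{Polynomial Weights}
Put $\lambda=\jb{v_*}/\jb v$ and $y=\jb{v'}^2/\jb v^2$. Since $|z||v\cdot e|\le|v||v_*|$, \eqref{vprime} gives
\begin{equation}\label{y}
y=\ct^2+\st^2\lambda^2+2\ct\st\,\xi,\qquad [\xi]_e=0,\quad |\xi|\le\lambda .
\end{equation}
In particular $y\le(\ct+\st\lambda)^2$. For $q\ge4$, Taylor's formula at $y=1$ yields
\begin{equation}\label{W1}
|[y^q-1]_e|+(y^q-1)^2\le C_q\,\theta^2(1+\lambda)^2(1+\st\lambda)^{4q}.
\end{equation}
Expanding at $y=\ct^2$ instead, and using $(1-\ct^q)^2\le1-\ct^{2q}$, we get the Povzner inequality
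\begin{equation}\label{W2}
\int b\,\Big(y^q-1+\frac12(y^{q/2}-1)^2\Big)d\sigma\le-a_q+C_q\lambda^2\qquad(\lambda\le1).
\end{equation}
Here $a_q=\frac12\int b\,(1-\ct^{2q})\,d\sigma$ tends to infinity with $q$, because $b$ is not integrable.

\section{Interaction Estimate}\label{s3}

In Sections \ref{s3}--\ref{s5}, $f$ is a smooth solution on $[0,T)$, $T\le\infty$, with
\[
M=\iint f_0\ge1/K,\qquad \iint f_0\,(\jb v^2+|\log f_0|)\le K .
\]
Constants may depend on $B$ and $K$, but not on $T$. The letter $I$ denotes a compact subinterval of $[0,T)$ of length at most $1$, and $\cT=\pa_t+v_1\pa_x$. A bar denotes the mean over $\TT$. Put $j=\int v_1f\,dv$. After a Galilean transformation we may assume $\bar j=0$.

The conservation laws and the $H$-theorem give $\iint f(\jb v^2+|\log f|)\lesssim1$ for all $t$. Therefore
\[
\mathfrak m(\ell)=\sup_t\ \sup_{|S|\le2\ell}\int_S\rho\,dx
\]
tends to $0$ with $\ell$, at a rate depending only on $K$. As in \cite{ADVW}, the inequality $a\log(a/a')-a+a'\ge(\sqrt a-\sqrt{a'})^2$ and \eqref{canc} show that the entropy dissipation is at least $E(\sqrt f)-C_0N(f)$. Hence
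\begin{equation}\label{entropy}
\int_I\!\int_\TT\cD(\sqrt f)\lesssim1+\int_I\!\int_\TT N(f)<\infty .
\end{equation}
(To avoid the zeros of $f$, compute with $f+\ep e^{-|v|^2}$. The error is $O(\ep|\log\ep|)$, and Fatou's lemma applies.)

For $0<\ell\le1/2$ let $\kappa_\ell(x)=\frac12\sgn(x)(1-|x|/\ell)_+$ on $|x|\le1/2$, extended periodically. Then $\kappa_\ell'=\delta_0-(2\ell)^{-1}1_{|x|<\ell}$. We write $\kappa=\kappa_{1/2}$, so that $\kappa'=\delta_0-1$. Define
\[
\Psi(t,x,v)=\iint\kappa_\ell(x-\tilde x)\,\chi(v,w)f(t,\tilde x,w)\,d\tilde x\,dw .
\]
Then $\Psi(t,x,\cdot)\in C\mathfrak m(\ell)\cA$. By the equation,
\[
\cT\Psi=\iint\kappa_\ell'(x-\tilde x)(v_1-w_1)\chi f+\iint\kappa_\ell(x-\tilde x)\,\chi\,Q(f,f).
\]
Applying \eqref{H1} in the variable $w$, we obtain
\begin{equation}\label{Psi}
\cT\Psi\ge\int(v_1-w_1)\chi(v,w)f(t,x,w)\,dw-\frac C\ell-C\int_{|x-\tilde x|<\ell}\cD(\sqrt f)(t,\tilde x)\,d\tilde x .
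\end{equation}

\begin{prop}\label{count}
We have $\int_I\int_\TT\cD(\sqrt f)\,dxdt\lesssim1$.
\end{prop}

\begin{proof}
Integrate $\frac d{dt}\iint\Psi f=\iint f\,\cT\Psi+\iint\Psi\,Q(f,f)$ over $I$. By \eqref{Psi} and \eqref{H1},
\[
\int_I\!\int_\TT X(f)\lesssim\frac1\ell+\mathfrak m(\ell)\int_I\!\int_\TT\cD(\sqrt f).
\]
By symmetry, $N(f)\le2N_1(f)$. So \eqref{entropy} and \eqref{H2} give
\[
\int_I\!\int_\TT\cD(\sqrt f)\lesssim\frac1{\delta^2\ell}+\big(\delta^s+\delta^{-2}\mathfrak m(\ell)\big)\int_I\!\int_\TT\cD(\sqrt f).
\]
Choose $\delta$ small, and then $\ell$ small.
\end{proof}

For an even integer $p\ge2$ put
\[
F=(\jb v^kf)^p,\qquad Y(t)=\iint F\,dxdv,\qquad J(\Theta)=p\int\Theta\,\jb v^{kp}f^{p-1}Q(f,f)\,dv .
\]
Thus $J(\Theta)=\int\Theta\,\cT F\,dv$. The next lemma involves only the velocity variable.

\begin{lemm}\label{key}
For $k\ge k_0(p,B)$ there are $\eta_*\in(0,1/2]$ and $\Lambda>0$, depending only on $p,k,B$, such that for all $\Theta\in1+\eta_*\cA$,
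\[
J(\Theta)\le-\frac18\cD(\sqrt F)+\Lambda X(F),\qquad J(\Theta)\le\Lambda N(F).
\]
\end{lemm}

Its proof is postponed to Section \ref{s7}. It yields the following bound.

\begin{prop}\label{Lp}
For $k\ge k_0$ there is $C_1=C_1(p,k,B,K)$ such that, for $I=[t_0,t_1]$,
\[
Y(t_1)+\int_I\!\int_\TT\cD(\sqrt F)\le C_1Y(t_0).
\]
\end{prop}

\begin{proof}
Fix $\ell$ so small that $\Theta=1-\Lambda\Psi$ belongs to $1+\eta_*\cA$ for all $(t,x)$. In
\[
\frac d{dt}\iint\Theta F=-\Lambda\iint F\,\cT\Psi+\int_\TT J(\Theta),
\]
the first term on the right of \eqref{Psi} cancels the term $\Lambda X(F)$ of Lemma \ref{key}. Therefore
\[
\frac d{dt}\iint\Theta F+\frac18\int_\TT\cD(\sqrt F)\le C\Big(1+\int_\TT\cD(\sqrt f)\Big)Y .
\]
Since $1/2\le\Theta\le3/2$, Gronwall's lemma and Proposition \ref{count} finish the proof.
\end{proof}

\section{Pointwise Estimate}\label{s4}

\begin{prop}\label{DG}
Suppose that $\sup_{t<T}\|\jb v^{q}f(t)\|_{L^p}<\infty$ for all finite $p,q$. Then, for each $k$, $\sup_{t<T}\|\jb v^kf(t)\|_{L^\infty}$ is bounded in terms of $B$, $K$, $\|\jb v^kf_0\|_{L^\infty}$ and finitely many of these norms, independently of $T$.
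\end{prop}

Theorem \ref{apriori} follows from Propositions \ref{Lp} and \ref{DG}. We use De Giorgi's method with weighted levels, as in \cite{AMSY}. Since vacuum is allowed, we measure a level set only where collisions can increase $f$. In this section constants may depend on the norms in the hypothesis.

\subsection{Energy Estimate}
Let $P=\int v_1^2f\,dv$. The mass, energy and entropy bounds prevent concentration near $v_1=0$, so $\bar P\ge c_0>0$. The function $\kappa*j$ is bounded, and $\cT(\kappa*j)=\bar P-P+v_1j$. Put
\[
\tilde f=e^{-\kappa*j}f,\qquad \omega=\jb v^{-k},\qquad a(t,x)=\int\jb v^{k+3}f\,dv .
\]
Then $\tilde f\approx f$, $\nu\le\jb va$, and $\cT\tilde f\le Q(f,\tilde f)+(2\jb va-c_0)\tilde f$.

Apply \eqref{carl} to $\omega$. The first order term has mean zero. Every point $\tilde v$ of the segment $[v,v']$ satisfies $|\tilde v-w|\ge|v-w|$, hence $\jb v\lesssim\jb{\tilde v}\jb w$. Taylor's formula and \eqref{canc} therefore give $|Q(f,\omega)|\lesssim\jb v^3a\,\omega$.

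For $m\ge\max\{1,\sup\tilde f(0)/\omega\}$ let $g=g_m=(\tilde f-m\omega)_+$, so that $g(0)=0$. Where $g>0$, we have $Q(f,\tilde f-m\omega)\le Q(f,g)$ and $m\omega\le\tilde f$. So for bounded $\Theta(v)\ge0$,
\begin{equation}\label{level}
\begin{split}
\int\Theta\,\cT(g^2)\,dv\le{}&\iiint Bf_*\big\{(\Theta'g'^2-\Theta g^2)+(\Theta'-\Theta)g^2-\Theta'(g'-g)^2\big\}\\
&+2\int\Theta\,(C\jb v^3a-c_0)\,g\tilde f\,dv .
\end{split}
\end{equation}
Take $\Theta=1$, and use \eqref{canc} and $g\le\tilde f$. For some $C_2\ge C$ we get
\[
\frac d{dt}\iint g^2+c_0\iint g^2+\int_\TT\cD(g)\le\iint(C_2\jb v^3a-c_0)\,g\tilde f .
\]
This leads us to define
\[
A_m=\{(t,x,v):\ g_m>0,\ C_2\jb v^3a>c_0\},\qquad \mu(m)=\sup_I|A_m\cap\{t\in I\}| .
\]
Chebyshev's inequality gives $\mu(m)\lesssim m^{-2}$. We take $m$ large, so that $\mu=\mu(m)$ is small. By H\"older's inequality, for every $\ep>0$,
\begin{equation}\label{U}
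\sup_t\iint g^2+\int_I\!\int_\TT\cD(g)\lesssim\sup_I\int_{A_m\cap\{t\in I\}}\jb v^3af^2\le C_\ep\,\mu^{1-\ep}.
\end{equation}

Next put $X_0(G)=\iint z_1^2|z|^{-1}GG_*\,dv_*dv$, and let $\Theta=1-\kappa(x-\tilde x)\chi_0(v,w)$. This kernel is symmetric in $(x,v)$ and $(\tilde x,w)$, and takes values in $[1/2,3/2]$. With $G=G(t,x,v)$ and $\tilde G=G(t,\tilde x,w)$, we have
\begin{equation}\label{two}
\int_\TT X_0(G)=-\frac d{dt}\int\Theta G\tilde G+\int(v_1-w_1)\chi_0\,G\tilde G+2\int\Theta\,\tilde G\,\cT G,
\end{equation}
where the integrals on the right are in $x,v,\tilde x,w$. Take $G=g^2$. The last term is bounded above by means of \eqref{level}, \eqref{canc}, \eqref{H1} and \eqref{U}. For the middle term use $\iint\jb vg^2\lesssim(\iint g^2)^{1/2}$. With $\ep=1/9$ we obtain
\begin{equation}\label{X0}
\int_I\!\int_\TT X_0(g_m^2)\lesssim\mu^{4/3}.
\end{equation}

\subsection{Iteration}
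We claim that there is $\alpha>0$ such that
\begin{equation}\label{iter}
\mu(m+2\tau)\lesssim\tau^{-4}\mu(m)^{1+\alpha},\qquad0<\tau\le1 .
\end{equation}
We may assume $\mu>0$. Let $R=\mu^{-\ep}$ and $H(t,x)=\|\jb v^{2k+8}f\|_{L^2_v}$. Since $f\gtrsim\omega$ on $A_m$, the part of $A_{m+2\tau}\cap\{t\in I\}$ where $\jb v>R$ or $H>R$ has measure at most $C_\ep R^{-2/\ep}=C_\ep\mu^2$.

On the remaining part we distinguish two cases, according to the size of
\[
S=S(t,x)=\{v:\ g_{m+\tau}>0\}.
\]
Let $0<\eta<1$. Below, $n$ is a large integer depending only on $k$.

(1) \emph{The case $|S|>\eta$.} Since $H\le R$, Chebyshev's inequality gives $|S\cap B_{R'}|\ge\eta/2$ for $R'=CR/\eta$. For any $v$, at least half of this set lies outside the slab $|w_1-v_1|\le c\eta/R'^2$. As $g_m\ge\tau\omega$ on $S$, it follows that
\[
X_0(g_m^2)\gtrsim\tau^4(\eta/R)^n|S\cap B_R| .
\]
By \eqref{X0}, this case contributes a measure $\lesssim\tau^{-4}(R/\eta)^n\mu^{4/3}$.

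(2) \emph{The case $|S|\le\eta$.} By \eqref{Phi}, $\Phi(r)^{-1/3}\lesssim r+1/r$. H\"older's inequality then gives $a\lesssim\nu(v)^{1/4}(\jb vH)^{3/4}$. At the points considered $a\gtrsim R^{-3}$, so $\nu(v)\gtrsim R^{-18}$. By \eqref{cov},
\[
\int\Phi f_*\,[1_S(v')]_e\,dv_*\le\jb vH\,(\st^{-3}\eta)^{1/2}\le\frac12\nu(v)\qquad\text{for }\theta\ge\theta_1=CR^{14}\eta^{1/3}.
\]
The function $g_{m+\tau}$ vanishes outside $S$ and is at least $\tau\omega$ at $v$. So, if $\theta_1\le1$,
\[
\iint Bf_*(g_{m+\tau}'-g_{m+\tau})^2\,d\sigma dv_*\gtrsim\theta_1^{-2s}\,\nu\,\tau^2\omega^2\gtrsim\tau^2R^{-n}\eta^{-2s/3}.
\]
By \eqref{U} at the level $m+\tau$, this case contributes a measure $\lesssim\tau^{-2}R^n\eta^{2s/3}\mu^{1-\ep}$.

Choose $\eta=\mu^{1/(6n)}$, and then $\ep$ small depending on $n$ and $s$. Then $\theta_1\le1$ for small $\mu$, and \eqref{iter} follows.

Finally fix $m_0$ large and apply \eqref{iter} to the levels $m_0+1-2^{-i}$. Since $\mu(m_0)\lesssim m_0^{-2}$, the iteration gives $\mu(m_0+1)=0$. By \eqref{U}, $g_{m_0+1}=0$. This proves Proposition \ref{DG}.

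\section{Uniform Estimate}\label{s5}

In this section and the next, $\Phi(r)=r$ and $0<s<1/2$. We use the following known coercivity estimate. If $f(v)$ has mass bounded above and below, and energy and entropy bounded above, then $\nu\approx\jb v$ and
\begin{equation}\label{coer}
\cD(u)\gtrsim\|u\|_{H^s(\RR^3)}^2+\int\jb vu^2\,dv,
\end{equation}
with constants depending only on these bounds. This follows from \cite[Proposition 2.1]{AMUXY3}, since $E(u)\ge-2(Q(f,u),u)$.

\subsection{Positivity in the Velocity Variable}
Let $Q_1(g,h)=\iint_{\theta\ge\pi/4}Bg'_*h'\,d\sigma dv_*$. The next two lemmas are a version of Carleman's spreading argument.

\begin{lemm}\label{geom}
There is $\eta_0\in(0,1)$ with the following property. Suppose that $a-v_0\perp a_*-v_0$, that $|a_*-v_0|=2|a-v_0|=2L$, and that $0<r\le L/100$. If $A\subset B(a,r)$ and $A_*\subset B(a_*,r)$ fill these balls up to measure $\eta_0r^3$, then $Q_1(1_{A_*},1_A)\ge c(L,r)>0$ on $B(v_0,r/10)$.
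\end{lemm}

\begin{proof}
Fix $v\in B(v_0,r/10)$. For $(v',v_*')$ in the product of the two balls, $\tan(\theta/2)$ lies between $0.49$ and $0.51$, so $\pi/4<\theta<\pi/2$. By \eqref{carl}, $B\,d\sigma dv_*$ is there comparable to $\delta((v'-v)\cdot(v'_*-v))\,dv'dv'_*$. Both marginals of this measure have density $\lesssim r^2/L$. Its total mass is $\gtrsim r^5/L$, because for $v_*'\in B(a_*,r/10)$ the plane through $v$ orthogonal to $v'_*-v$ passes within $r/2$ of $a$. So $A\times A_*$ carries at least half of the mass if $\eta_0$ is small.
\end{proof}

\begin{lemm}\label{pos}
Given $K_1,K_2\ge1$, $R\ge2K_1$ and $\eta>0$, there is $\ep>0$ with the following property. If $g(v)\ge0$ satisfies $\int g\ge1/K_1$, $\int g(\jb v^2+|\log g|)\le K_1$ and
\[
\int_{B_{3R}}1_{g\le\delta}\,Q_1(g,g)\,dv\le K_2\sqrt\delta\qquad(0<\delta\le1),
\]
then $|\{g\le\ep\}\cap B_R|\le\eta$.
\end{lemm}

\begin{proof}
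Otherwise there are such functions $g_n$ with $|\{g_n\le1/n\}\cap B_R|>\eta$. Along a subsequence, $g_n\rightharpoonup g$ in $L^1$, and $\int_{B_R}g>0$. By Lions' compactness theorem for the gain term \cite{Lions}, $Q_1(g_n,g_n)\to G=Q_1(g,g)$ strongly in $L^1$. Hence
\begin{equation}\label{lims}
\limsup_n\int_{B_{3R}}1_{g_n\le\delta}\,G\le K_2\sqrt\delta .
\end{equation}
On $\{g=0\}$ we have $g_n\to0$ in $L^1$. So \eqref{lims} shows that $g>0$ a.e.\ on $\{G>0\}\cap B_{3R}$.

Let $\bar v\in B_R$ be a density point of $\{g>0\}$. Lemma \ref{geom} with small $L$ gives $G>0$, and thus $g>0$ a.e., near $\bar v$. Suppose that $g>0$ a.e.\ on an open ball centered at $\bar v$. Every point $v_0$ of its closure admits points $a,a_*$ as in Lemma \ref{geom} inside the ball. So $G>0$ on a larger ball. It follows that $G>0$ on $B(\bar v,2R)\supset B_R$. The integral of $G$ over any subset of $B_R$ of measure $\eta$ is then bounded below. This contradicts \eqref{lims} for small $\delta$.
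\end{proof}

\subsection{A Multiplier for the Vacuum Region}
For large $V$, put $a=V(1,\frac12,0)$ and $a_*=V(1,-2,0)$. Let $\cG=\cG(V,\ep)$ be the set of $(t,x)$ such that $f(t,x,\cdot)\ge\sqrt\ep$ on $B(a,10)\cup B(a_*,10)$, except on a set of measure at most $\eta_0$.

\begin{lemm}\label{mult}
For every $\eta>0$ there are $V$ and $\ep$, depending only on $\eta,B,K$, such that for every $I$ there is $\Pi\in C^1(I\times\TT)$ with
\[
|\Pi|+|\pa_x\Pi|\le\eta,\qquad \pa_t\Pi\ge1_{\cG^c}.
\]
\end{lemm}

\begin{proof}
\emph{Step 1.} Let $\beta:[0,\infty)\to[0,1]$ be smooth, convex and decreasing, with derivative $\dot\beta$. Let $0\le\zeta\in C_0^\infty(\RR^3)$ and $\theta_1\le\pi/4$. We show that
\begin{equation}\label{ren}
\int\zeta\dot\beta(f)Q(f,f)+\int\zeta|\dot\beta(f)|Q_1(f,f)\le C_\zeta\Big(\theta_1^{1-2s}+\theta_1^{-2s}\sup_rr|\dot\beta(r)|\Big)\int\jb v^2f .
\end{equation}
Since $Q(f,f)\ge\cL f$ and $\dot\beta\le0$, we may replace $Q(f,f)$ by $\cL f$. For $\theta>\theta_1$, write $\dot\beta(f)(f'-f)=f|\dot\beta(f)|-|\dot\beta(f)|f'$. This produces the term with $Q_1$ and the term with $\theta_1^{-2s}$. By convexity and the pre-post collisional change of variables, the part $\theta\le\theta_1$ is at most
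\[
\iiint_{\theta\le\theta_1}Bf_*\big\{(\zeta'-\zeta)\beta(f)-\big(\zeta'\beta(f')-\zeta\beta(f)\big)\big\}\le\iiint_{\theta\le\theta_1}Bf_*|\zeta'-\zeta| .
\]
Here we used the sign in \eqref{canc}. Finally $\int|z|[\,|\zeta'-\zeta|\,]_e\,dv\le C_\zeta\,\theta\jb{v_*}^2$ by \eqref{cov}, and \eqref{ren} follows.

Take $\beta(r)=(1+\sqrt{r+\ep})^{-1}$, integrate \eqref{ren} over $I\times\TT$, and let $\ep\to0$. The first term is a total derivative, so for every $R$,
\begin{equation}\label{Q1}
\int_I\!\int_\TT\ \sup_{0<\delta\le1}\delta^{-1/2}\int_{B_{3R}}1_{f\le\delta}\,Q_1(f,f)\,dv\le C_R .
\end{equation}

\emph{Step 2.} Let $0\le\zeta\le1$ equal $1$ on $B(a,10)\cup B(a_*,10)$ and vanish outside the concentric balls of radius $11$. Put
\[
\beta(r)=\frac1{|\log\ep|}\log\frac{1+r}{\ep+r},\qquad Z=\int\zeta\beta(f)\,dv,\qquad Z_1=\int v_1\zeta\beta(f)\,dv .
\]
Then $Z\lesssim1$ and $|Z_1-VZ|\lesssim1$, uniformly in $V$ and $\ep$. Since $\beta(\sqrt\ep)=1/2$, we have $Z\ge\eta_0/2$ outside $\cG$.

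Let $S=\pa_tZ+\pa_xZ_1$. With $\theta_1=|\log\ep|^{-1}$, \eqref{ren} gives $\int_I\int S_+\le C_V|\log\ep|^{2s-1}$, which is at most $1$ for small $\ep$. Also $|\int_I\int S|\lesssim1$. Hence $\int_I\int|S|\lesssim1$, uniformly in $V$.

We can also arrange that
\begin{equation}\label{rhoZ}
\int_I\!\int_\TT\rho Z\le1/V .
\end{equation}
Indeed, choose successively $K_1$, $R\ge\max\{2K_1,4V\}$ and $K_2$ large. By \eqref{Q1} and Chebyshev's inequality, $f(t,x,\cdot)$ satisfies the hypotheses of Lemma \ref{pos}, except where $\rho<1/K_1$ and on a set of small measure. These exceptions carry arbitrarily little mass, since $\rho$ is uniformly integrable. Elsewhere $Z\to0$ uniformly as $\ep\to0$, by Lemma \ref{pos}.

\emph{Step 3.} Let $\Pi_0=-V^{-1}\kappa*Z$. Then $|\Pi_0|+|\pa_x\Pi_0|\lesssim1/V$, and $V\pa_t\Pi_0=Z_1-\bar Z_1-\kappa*S$. Thus
\[
|\pa_t\Pi_0-(Z-\bar Z)|\le q(t):=\frac CV\Big(1+\int_\TT|S|\Big),\qquad\int_Iq\lesssim\frac1V .
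\]
The continuity equation gives $|\int_I\int\rho\,\pa_t\Pi_0|\lesssim1/V$. With \eqref{rhoZ}, this yields $M\int_I\bar Z\lesssim1/V$. For large $V$, the function
\[
\Pi=\frac2{\eta_0}\Big(\Pi_0+\int_{\min I}^t(\bar Z+q)\Big)
\]
has the required properties.
\end{proof}

\subsection{Upper and Lower Bounds}

\begin{prop}\label{unif}
For $p,k$ as in Proposition \ref{Lp}, $\sup_{t<T}Y(t)\le C(1+Y(0))$. Consequently the bound of Theorem \ref{apriori} is independent of $T$.
\end{prop}

\begin{proof}
Let $I=[t_0,t_0+1]$ and $Y_0=Y(t_0)$. By Proposition \ref{Lp}, $Y(t_0+1)\le C_1\int_IY$. It is therefore enough to prove
\begin{equation}\label{goal}
\int_IY\,dt\le\frac{Y_0}{2C_1}+C .
\end{equation}
The last assertion then follows from Proposition \ref{DG}.

Lemma \ref{key} with $\Theta=1\pm\eta_*\varphi$ gives $\eta_*|J(\varphi)|\le\Lambda N(F)-J(1)$. Since $\int_I\int J(1)\ge-Y_0$, we get
\begin{equation}\label{source}
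\int_I\!\int_\TT\sup_{\varphi\in\cA}|J(\varphi)|\lesssim Y_0 .
\end{equation}
Test the equation for $F$ with $\sgn(v_1)\,\kappa*\rho$. We have
\[
\cT\big(\sgn(v_1)\,\kappa*\rho\big)=\sgn(v_1)(v_1\rho-j)-M|v_1|\le\nu-M|v_1| .
\]
With \eqref{source} this gives the first of the bounds
\begin{equation}\label{flux}
\int_I\!\iint|v_1|F\lesssim Y_0,\qquad\int_I\!\int_\TT X_0(F)\lesssim Y_0^2 .
\end{equation}
The second follows from the first, \eqref{source} and \eqref{two}.

Let $\rho_F=\int F\,dv$. Testing with the function $\Pi$ of Lemma \ref{mult}, we find
\[
\iint_{\cG^c\cap\{t\in I\}}\rho_F\le\int_I\!\int_\TT\rho_F\,\pa_t\Pi\lesssim\eta Y_0 .
\]
Fix $\eta$ so that this is at most $Y_0/(4C_1)$.

On $\cG$, $f\ge\sqrt\ep\,1_A$ for some $A\subset B(a,10)$ of measure $1$. Since $\cD$ is monotone in $f$, \eqref{coer} holds on $\cG$. Write $\cD=\cD(\sqrt F)$. By the Sobolev embedding, for every $R$ and every set $S\subset\RR^3$,
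\[
\int_{|v|>R}F\lesssim\cD/R,\qquad\int_SF\lesssim|S|^{2s/3}\cD .
\]
We deduce that, on $\cG$ and for every $\delta>0$,
\begin{equation}\label{alt}
\rho_F\le\delta\cD+C_\delta\,\rho^p,\qquad\rho_F\le\delta\cD+C_\delta X_0(F)^{1/2}.
\end{equation}
To see this, take $R$ large and then $d$ small. For the first inequality use $S=\{f>\rho/d\}$, which has measure at most $d$. For the second, put $m=\int_{B_R}F$. If some slab $\{|v_1-c|\le d\}\cap B_R$ carries half of $m$, then $m\lesssim(dR^2)^{2s/3}\cD$. Otherwise $X_0(F)\ge d^2m^2/(4R)$.

Use the first inequality of \eqref{alt} where $\rho\le K_1$. Use the second on $\{\rho>K_1\}$, which has measure at most $M/K_1$ in $I\times\TT$. By Proposition \ref{Lp} and \eqref{flux},
\[
\iint_{\cG\cap\{t\in I\}}\rho_F\le\big(C_1\delta+C'_\delta K_1^{-1/2}\big)Y_0+C_\delta K_1^p .
\]
Taking $\delta$ small and then $K_1$ large proves \eqref{goal}.
\end{proof}

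Lower bounds that generate themselves were obtained in \cite{HST}, starting from positivity on a ball. Here no such assumption is needed.

\begin{prop}\label{lower}
For $0<\tau\le1$ we have $\rho\ge c_\tau>0$ on $[\tau,T)\times\TT$. The constant depends only on $\tau,B,K$ and $\sup_t\|\jb v^7f(t)\|_{L^\infty}$.
\end{prop}

\begin{proof}
Let $0\le\zeta\le1$ be smooth, equal to $1$ on $B_{1/2}$ and supported in $B_1$. By \eqref{carl}, $|\cL\zeta|\le C_3$ on $B_1$. Put $C_4=\tau^{-1}+2C_3+1$. Apply Lemma \ref{mult} on $I=[t_0,t_0+\tau]$ with $\eta=1/(4C_4)$, and set
\[
\psi=\delta\Big(\frac{t-t_0}\tau+2\zeta(v)-\frac94-C_4\Pi(t,x)\Big).
\]
Then $\psi\le\delta$ everywhere, and $\psi\le0$ if $t=t_0$ or $|v|\ge1$.

Suppose that $f-\psi$ is somewhere negative. Its minimum is then attained at a point with $t>t_0$ and $|v|<1$. At that point $\cL f\le\cT f\le\cT\psi$, so
\[
0\le\cL(f-\psi)\le\cT\psi+2C_3\delta<\delta C_4(1-\pa_t\Pi).
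\]
This is impossible outside $\cG$. On $\cG$, Lemma \ref{geom} with $v_0=0$ and $r=10$ gives $\cL(f-\psi)\ge c\sqrt\ep(\sqrt\ep-\delta)$. For small $\delta$ this exceeds $\delta C_4$, which is again impossible. Hence $f\ge\psi$, and $f(t_0+\tau)\ge\delta/2$ on $\TT\times B_{1/2}$.
\end{proof}

\section{Construction of Global Solutions}\label{s6}

Let $L^p_k$ and $H^s_k$ denote the spaces in $v$ with weight $\jb v^k$. We say that $f$ satisfies (H) if $\rho$ is bounded above and below by positive constants, and $\int|v|^2f\,dv$ and $\int f\log f\,dv$ are bounded above. We use three known results, stated for our kernel and for $x\in\TT^3$.

\begin{enumerate}
\item[(A)] (Li, Li and Xu \cite{LLX}.) For a non-negative Schwartz datum with positive density there is, on some $[0,T]$, a non-negative weak solution that satisfies (H) and $\pa_x^\alpha f\in L^\infty_tL^2_xL^2_{18}\cap L^2_{t,x}H^s_{18}$ for $|\alpha|\le3$. It is unique in a class that is invariant under translations in $x$.
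\item[(B)] (\cite[Theorem 1.1]{He}.) $|(Q(g,h),\varphi)|\lesssim\|g\|_{L^2_4}\|h\|_{H^s_2}\|\varphi\|_{H^s}$.
\item[(C)] (Imbert and Silvestre \cite{IS}; here $\gamma=1$ and $\gamma+2s\le2$.) If a smooth, rapidly decaying solution satisfies (H) on $(0,T)$, then every $\jb v^k\pa^\alpha_{t,x,v}f$ is bounded on $[\tau,T)$. The bound depends only on $k,\alpha,\tau,B$ and the constants in (H). If $T=\infty$, then by \cite{IMS} and \cite[Theorem 2]{DV} the solution converges to its Maxwellian at the rate $O(t^{-\infty})$.
\end{enumerate}

By uniqueness, the solution in (A) is plane symmetric if its datum is. Since (C) and our estimates concern smooth solutions, we first check that it is one.

\subsection{Local Smooth Solutions}

\begin{lemm}\label{local}
If $0\le f_0\in\cS$ has positive density, the solution in {\rm(A)} belongs to $C^\infty([0,T];\cS)$.
\end{lemm}

\begin{proof}
Constants may depend on $f$. Let $\cZ=\bigcap_k\big(L^\infty_tL^2_xL^2_k\cap L^2_{t,x}H^s_k\big)$.

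\emph{Step 1: moments.} Let $\phi_n(0)=\dot\phi_n(0)=1$ and $\ddot\phi_n(r)=\min\{1+r,n\}^k$, and put $U=\phi_n(|v|^2)$. For $|v_*|\le|v|$, convexity and Taylor's formula give, as in \eqref{y},
\[
|z|\,[U'+U'_*-U-U_*]_e\lesssim\theta^2|v|^3|v_*|^2\,\ddot\phi_n(2|v|^2)\lesssim\theta^2|v_*|\,U,
\]
uniformly in $n$. By (H) and Gronwall's lemma, $f\in L^\infty_tL^1_xL^1_k$ for all $k$. Interpolation with the bounds in (A) gives
\begin{equation}\label{interp}
\pa_x^if\in L^\infty_{t,x}(L^1_k\cap L^2_4)\cap L^2_{t,x}L^2_k\qquad(i\le2,\text{ all }k).
\end{equation}

\emph{Step 2: weighted estimates.} Let $W=\jb v^k$ with $k\ge8$. We claim that
\begin{equation}\label{tri}
|(Q(g,h),W\varphi)|\le C\|h\|_{L^1_1}\|Wg\|_{L^2_{1/2}}\|\varphi\|_{L^2_{1/2}}+C_k\|g\|_{L^2_4}\|h\|_{H^s_{k+3}}\|\varphi\|_{H^s},
\end{equation}
with $C$ independent of $k$. Split $\varphi=\sum\varphi_i$ by a dyadic partition of unity, with $2^{i-1}\le\jb v\le2^{i+1}$ on the support of $\varphi_i$. Split $h=h_i^-+h_i^+$ by smooth cutoffs supported in $\jb v\le2^{i-3}$ and $\jb v\ge2^{i-4}$. By (B), the terms with $h_i^+$ sum to the last term of \eqref{tri}. For $h_i^-$ only the gain term remains. There $\jb v\le\jb{v'}/4$, so \eqref{y} gives $W'\le(4\st/3)^kW_*$. As $4\st/3<1$, the Cauchy--Schwarz inequality and \eqref{swap} give the first term.

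Next let $u=Wh$ and $r=W'/W$. Then $2(Q(f,h),W^2h)=\iiint Bf_*(2ruu'-2u^2)$, and
\[
2ruu'-2u^2\le(u'^2-u^2)+\Big(r^2-1+\frac12(r-1)^2\Big)u^2-\frac14(u'-u)^2 .
\]
Use \eqref{W2} for small $\lambda$. For other $\lambda$ use \eqref{W1}, $|z|\le C_k\jb{v_*}$ and \eqref{interp}. This gives
\begin{equation}\label{lin}
2(Q(f,h),W^2h)\le-\frac14E(u)-(a_k-C_0-1)N(u^2)+C_k\|u\|_{L^2}^2 .
\end{equation}
For the bounded weights $W_\ep=W(1+\ep\jb v^2)^{-k/2}$, the bound \eqref{W1} holds with $(W_\ep'/W_\ep)^2$ in place of $y^k$, uniformly in $\ep$. So for $W_\ep$ the left side of \eqref{lin} is at most $-\frac14E(u)+C_k\|u\|^2_{L^2_{1/2}}$.

Perform the energy estimate with weight $W_\ep$ for $f$, $\pa_xf$ and $\pa_x^2f$ in turn, using \eqref{coer}, \eqref{interp} and \eqref{tri}. Letting $\ep\to0$ shows that these three functions belong to $\cZ$. In particular $f\in L^2_tL^\infty_xH^s_k$ for all $k$.

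\emph{Step 3: higher derivatives.} Suppose that $h\in\cZ$ solves
\[
\cT h=Q(f,h)+Q(h,f^\sharp)+S,
\]
where $f^\sharp$ is bounded in $L^\infty_{t,x}L^1_1$ and in every $L^2_tL^\infty_xH^s_k$. For large $k$, the term with $a_k$ in \eqref{lin} absorbs the first term of \eqref{tri}. By \eqref{coer} and Gronwall's lemma,
\begin{equation}\label{stab}
\|h\|_{L^\infty_tL^2_xL^2_k}+\|h\|_{L^2_{t,x}H^s_k}\le C_k\big(\|h(0)\|_{L^2_xL^2_k}+\|S\|_{L^2_{t,x}H^{-s}_k}\big).
\end{equation}

We prove $\pa_x^i\pa_v^\beta f\in\cZ$ by induction on $(|\beta|,i)$ in lexicographic order, starting after $(0,2)$. Let $h$ be obtained by replacing one of the derivatives by a difference quotient. Then $h\in\cZ$ solves an equation of the above form, in which $f^\sharp$ is a translate of $f$. The source $S$ consists of commutators with $v_1\pa_x$, which have fewer $v$-derivatives, and of terms $Q(h_1,h_2)$ with both factors bounded in $\cZ$.

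In each such term, the $x$-derivative of one factor is also bounded in $\cZ$. Indeed, if $\beta\ne0$, one factor has fewer than $|\beta|$ derivatives in $v$. If $\beta=0$ and $i\ge3$, one factor has at most $i-2$ derivatives in $x$. By \eqref{tri} and $H^1(\TT)\subset L^\infty$, $S$ is bounded in every $L^2_{t,x}H^{-s}_k$. So \eqref{stab} closes the induction. Time derivatives are obtained from the equation.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let first $f_0\in\cS$ have positive density. By Lemma \ref{local} there is a smooth solution, which we extend to a maximal interval $[0,T)$. Propositions \ref{unif} and \ref{lower} give the bound (1), and they give (H) on $[\tau,T)$ for every small $\tau>0$. By (C), all weighted derivatives of $f$ are bounded on $[2\tau,T)$.

If $T$ were finite, $f(t)$ would converge in $\cS$ as $t\to T$ to a function with positive density. Lemma \ref{local} would then extend the solution. Thus $T=\infty$, and (1) and (2) hold. If $f^\sharp$ is another smooth solution, \eqref{stab} applies to $h=f-f^\sharp$ with $S=0$. This proves (4).

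For general $f_0$, mollify it and add $n^{-1}e^{-|v|^2}$. The constants in (1) and (2) depend only on weighted $L^\infty$ norms of the datum and on a lower bound for its mass. They are therefore uniform in $n$, and a subsequence of the solutions $f_n$ converges in $C^\infty((0,\infty);\cS)$ to a solution $f$ satisfying (1) and (2).

By (1), $\frac d{dt}\iint f_n\varphi$ is bounded uniformly in $n$ for each test function $\varphi$. So $f$ attains $f_0$, and has the same mass, momentum and energy. Finally (3) follows from (C) and interpolation with (2). \qed

\section{Proof of Lemma \ref{key}}\label{s7}

We return to the general assumptions \eqref{B} and \eqref{Phi}. Let $k\ge16$, and let $\Theta=1+\eta_*\varphi$ with $\varphi\in\cA$ and $\eta_*\le1/2$. Put $h=\jb v^kf$, $u=h^{p/2}$ and $q=kp/2$, so that $F=u^2$. With $y$ and $\lambda$ as in \eqref{y},
\[
J(\Theta)=p\iiint Bf_*\big(\Theta'y^{k/2}hh'^{\,p-1}-\Theta h^p\big).
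\]
When the partner is much faster, we move the weight onto it by the identity $f_*h=\lambda^{-k}fh_*$. This is a familiar device in estimates with polynomial weights; see for instance \cite{AMSY}. By H\"older's inequality and \eqref{swap},
\begin{equation}\label{swap2}
\iint\Phi\,fh_*[h'^{\,p-1}]_e\,dv_*dv\le\st^{-6}N(F).
\end{equation}

For $L\ge40$, to be fixed later, let $\Sigma=\{\lambda\ge L,\ \st\lambda\ge1\}$. This set does not depend on $e$. Put $r=y^{q/2}$ outside $\Sigma$ and $r=1$ on $\Sigma$. Then $J(\Theta)\le J_1+J_2$, where
\[
J_1=2p\iiint_\Sigma Bf_*\,y^{k/2}hh'^{\,p-1},\qquad J_2=p\iiint Bf_*\big(\Theta'r^{2/p}hh'^{\,p-1}-\Theta h^p\big).
\]

\subsection{Estimate of $J_1$}
On $\Sigma$ we have $y^{1/2}/\lambda\le\lambda^{-1}+\st\le\min\{2\st,3/4\}$. By \eqref{swap2} and dominated convergence,
\begin{equation}\label{J1}
J_1\le2p\int b\,\min\{2\st,3/4\}^k\,\st^{-6}\,d\sigma\ N(F)\le N(F)
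\end{equation}
for all large $k$, independently of $L$.

\subsection{Estimate of $J_2$}
Young's inequality gives $p\,r^{2/p}hh'^{\,p-1}\le(p-2)u'^2+2ruu'$. Moreover
\begin{gather*}
\Theta'\big((p-2)F'+2ruu'\big)-p\Theta F=(p-1)(\Theta'F'-\Theta F)+(\Theta'r^2-\Theta)F-\Theta'(u'-ru)^2,\\
\Theta'(u'-ru)^2\ge\tfrac14(u'-u)^2-\tfrac12(r-1)^2F,\\
\Theta'r^2-\Theta=r^2-1+\eta_*\big\{(\varphi'-\varphi)+\varphi(r^2-1)+(\varphi'-\varphi)(r^2-1)\big\}.
\end{gather*}
With \eqref{canc} we obtain
\begin{equation}\label{J2}
J_2\le-\frac14E(u)+2pC_0N(F)+\iint\Phi\,\big\{A+\eta_*(\Omega_\varphi+A_1)\big\}f_*F,
\end{equation}
where
\[
A=\int b\,\Big(r^2-1+\frac12(r-1)^2\Big)d\sigma,\qquad A_1=\int b\,\big(\,|[r^2-1]_e|+(r^2-1)^2\big)d\sigma\ge|A| .
\]
For $\lambda\ge L$, only the angles with $\st<1/\lambda$ contribute to $A_1$. So \eqref{W1} gives
\begin{equation}\label{A1}
A_1\le C_{q,L}\quad(\lambda<L),\qquad A_1\le C_q\lambda^{2s}\quad(\lambda\ge L).
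\end{equation}

The growth in $\lambda$ is absorbed by the dissipation. Indeed, with $C_{p,k}$ independent of $L$,
\begin{equation}\label{fast}
\iint_{\lambda\ge L}\Phi\,\lambda^{2s}f_*F\le C_{p,k}L^{-2s}\cD(u).
\end{equation}
To prove this, distinguish the cases $h'\le h/2$ and $h'>h/2$ to get
\[
F\le4(u'-u)^2+2^{p-1}hh'^{\,p-1}.
\]
Integrate against $b\,d\sigma$ over $\lambda^{-2}\le\theta\le2\lambda^{-2}$. This set has measure $\approx\lambda^{4s}$, and on it $f_*h\le\theta^{k/2}fh_*$. By \eqref{swap2}, the left side of \eqref{fast} is at most
\[
C_pL^{-2s}\Big(E(u)+\int b\,\theta^{k/2}\st^{-6}\,d\sigma\ N(F)\Big),
\]
and the integral is finite because $k\ge16$.

\subsection{Choice of the Constants}
Take $k_0$ so large that, for $k\ge k_0$, \eqref{J1} holds and $a_q\ge2pC_0+3$. By \eqref{W2}, \eqref{A1} and \eqref{fast}, we can then fix $L$ so large that
\[
A\le-(2pC_0+2)\quad(\lambda\le1/L),\qquad\iint_{\lambda\ge L}\Phi A_1f_*F\le\frac1{32}\cD(u).
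\]
The region $\lambda\ge1/L$ is the one that defines $N_L$. Hence
\[
\iint\Phi Af_*F\le-(2pC_0+2)N(F)+\frac1{32}\cD(u)+CN_L(F).
\]
By \eqref{H1}, \eqref{A1} and \eqref{fast}, we can next fix $\eta_*$ so small that the terms with $\eta_*$ in \eqref{J2} contribute at most $\cD(u)/32$. Adding \eqref{J1} and \eqref{J2}, we arrive at
\[
J(\Theta)\le-\frac3{16}\cD(u)+CN_L(F).
\]
Since $N_L\le N$, this gives the second inequality of the lemma. The first follows from \eqref{H2} with $\delta$ small. \qed

\end{document}
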